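\documentclass[11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}_2}

\begin{document}

\title{The orientable genus of graphs in a fixed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A graph in a fixed non-orientable surface can have arbitrarily large orientable genus. Polynomial-time algorithms for this genus were found in the 1990s for the projective plane and the Klein bottle, but for other non-orientable surfaces it has been determined only up to an additive constant. Here we show that it can be computed exactly, in polynomial time, for every fixed surface. This answers a question that goes back to Robertson and Thomas. Our approach is to minimise over embeddings in pseudo-surfaces, where a face can be split at a repeated vertex at no cost. This leads, after a preliminary reduction, to a minimum genus embedding that differs from the given one only along boundedly many shortest paths and at boundedly many further corners.
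\end{abstract}

\maketitle

\section{Introduction}

In \cite{FHRR}, Fiedler, Huneke, Richter and Robertson determined the orientable genus of the graphs in the projective plane. This genus was already known to be unbounded \cite{ABY}, and they showed that it equals $\lfloor r/2\rfloor$ for an embedding of face-width $r\neq 2$. It can therefore be computed in polynomial time. In contrast, computing the genus is NP-hard in general \cite{Th}, and remains so for graphs that become planar when one vertex is deleted \cite{Mo01}.

Robertson and Thomas \cite{RT} found a formula for graphs of face-width at least four in the Klein bottle, and from it a polynomial-time algorithm. Their work raised the question of whether there is such an algorithm for each fixed non-orientable surface, and they conjectured a general formula for embeddings of large face-width. The formula involves the number of times that the graph must meet a system of curves whose removal leaves the surface orientable. Mohar \cite{Mo98} disproved this conjecture and proposed a modified one. Mohar and Schrijver \cite{MS} then proved that both formulae are correct up to an additive constant depending on the surface. As far as we know, theirs is the strongest general result, and the exact problem has remained open for every non-orientable surface with three or more crosscaps. The algorithms that test embeddability in a fixed surface, such as that of \cite{Mo99}, do not settle it, since the genus to be computed is unbounded.

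We show that the question has a positive answer. For every $k$, the orientable genus of a graph of Euler genus at most $k$ can be computed in polynomial time (Theorem~\ref{t.main}). There is no hypothesis on face-width or connectivity.

Our starting point is an idea of Ellis-Monaghan and Moffatt \cite{EMM}. To obtain a recursion for the Las Vergnas polynomial, they passed from graphs in surfaces to graphs in pseudo-surfaces, where a loop can be contracted to a pinch point. We make the same enlargement in the genus problem. If a face visits a vertex twice, then we may draw a loop across the face and contract it, so splitting the face in two. When pinch points are suitably charged for, this costs nothing. We may thus assume that no face repeats a vertex, and then that each face which is contractible in the given surface is accounted for by faces of the given embedding. This is done in Section~\ref{s.pseudo}. We also use the matroid perspective of \cite{EMM,Las80}, which measures how a subgraph separates a surface, to limit the branching of the curves along which we cut.

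In Section~\ref{s.reduce} we shrink the long thin parts of the surface, using the method of replacing pieces that have small boundary (see \cite{BFL}). Section~\ref{s.structure} contains the main structural result, Theorem~\ref{t.structure}. It says that, after this reduction, some minimum genus embedding alters only boundedly many more corners than must be altered to make the embedding orientable at all. In Section~\ref{s.alg} we show that one such embedding occurs in a list of polynomial length.

\section{Background on embedded graphs}

In this section we fix notation and collect some standard facts. A general reference is \cite{MT}. The integer $k$ is fixed throughout, and both the word \emph{bounded} and the notation $O(1)$ refer to bounds that depend only on $k$.

\subsection{Graphs in surfaces}

Graphs may have loops and multiple edges. Surfaces are closed and connected unless a boundary is mentioned. We write $\gamma(\Sigma)$ for the Euler genus of a surface $\Sigma$, and $g(G)$ for the orientable genus of a graph $G$. The Euler genus of $G$ is the least $\gamma(\Sigma)$ such that $G$ embeds in $\Sigma$. We use two published results. First, $g(G)$ is the sum of the genera of the blocks of $G$ \cite{BHKY}. Second, for each fixed surface there is a linear-time algorithm that embeds a given graph in it or reports that this is impossible \cite{Mo99}.

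Sets of edges are added modulo $2$, and a walk in a sum stands for the set of edges that it uses an odd number of times. We write $\partial F$ for the set obtained in this way from the boundary walk of a face $F$.

Let $H$ be cellularly embedded in $\Sigma$. For $A\subseteq E(H)$, let $n(A)$ be the nullity of the spanning subgraph $(V(H),A)$, and let $\rho(A)$ be the number of its regions in $\Sigma$. The bond matroid $B(H^*)$ has rank function $|A|-\rho(A)+1$, and it forms a matroid perspective $B(H^*)\to C(H)$ with the cycle matroid of $H$ \cite{EMM,Las80}. That is, the difference of the two rank functions is non-decreasing. By Euler's formula this difference is $\gamma(\Sigma)$ at $E(H)$, and so
\begin{equation}\label{e.gap}
n(A)-\rho(A)+1\leq \gamma(\Sigma).
\end{equation}

A contractible simple closed curve bounds a disc, which is unique unless the surface is a sphere. We also need the following well-known facts.

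\begin{lemma}\label{l.top}
Let $\Sigma$ be a surface other than the sphere, with $\gamma(\Sigma)\leq k$.
\begin{enumerate}
\item If every cycle of a graph $K\subset\Sigma$ is contractible, then $K$ lies in a union of pairwise disjoint closed discs.
\item Consider a family of disjoint non-contractible simple closed curves, or of non-contractible simple closed curves that are disjoint except for one common point, or of arcs that are disjoint except for two common ends. If the family is large enough in terms of $k$ and $t$, then two of its members bound an open annulus or an open disc that the other members divide into $t$ parts.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first item, each boundary circle of a regular neighbourhood of $K$ bounds a disc. Each component of the neighbourhood lies in one of these discs, since otherwise $\Sigma$ would be simply connected. Take the maximal discs.

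For the second, no region is a disc with just one side. Euler's formula then shows that all but boundedly many of the curves have on each side an annulus (in the first case) or a two-sided disc (in the other two). Hence there is a long run of such regions lying side by side.
\end{proof}

\subsection{Corners and re-embeddings}\label{ss.corners}

Let $G$ be cellularly embedded in $\Sigma$, with $\gamma(\Sigma)\leq k$. We describe its other embeddings by means of flags, as in \cite{Lins}. When $G$ is viewed as a ribbon graph, each edge has two ends and two sides. A \emph{flag} is an end of an edge together with a side of that edge. A \emph{corner} is a pair of flags that face each other across an angle at a vertex. The corners form a perfect matching $\mu$ of the flags. Joining flags that share an end or form a corner gives one cycle for each vertex, and joining flags that share a side or form a corner gives one cycle for each face.

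A \emph{re-embedding} is a perfect matching $\mu'$ of the flags for which the first construction again gives one cycle through the flags of each vertex. It determines a cellular embedding of $G$. Every cellular embedding of $G$ gives a re-embedding, once the two sides of each edge have been identified with its two sides in $\Sigma$. The corners in $\mu\setminus\mu'$ are said to be \emph{broken}.

Suppose that removing the corners $\{a,b\}$ and $\{a',b'\}$ cuts the cycle of a vertex into a path from $a$ to $a'$ and a path from $b$ to $b'$. To \emph{twist} these corners is to replace them by $\{a,b'\}$ and $\{a',b\}$. This changes the number of faces by at most one. No re-embedding breaks exactly one corner at a vertex, and one that breaks exactly two must twist them.

The \emph{radial graph} $R\subset\Sigma$ has a \emph{node} for each vertex and each face of $G$. Its edges are the corners, each of which joins its vertex to its face. The two flags of a corner correspond to the two sides of this edge. The faces of $R$ are \emph{quadrilaterals}, one for each edge of $G$. If $G$ is loopless and $2$-connected, then $R$ has no contractible cycle of length two, as this would pass through a cut vertex.

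A set of corners is \emph{even} if every node has even degree in it, and is a \emph{boundary} if it is a sum of boundaries of quadrilaterals. Every contractible closed walk in $R$ gives a boundary. The boundaries have codimension $\gamma(\Sigma)$ among the even sets. So, as in \cite{EN}, we can fix a linear map $h$ from sets of corners to $\F^k$ such that an even set $Z$ is a boundary if and only if $h(Z)=0$.

A \emph{colouring} gives one of two colours to each flag, so that flags sharing an end or a side have different colours. The set of monochromatic corners of a colouring is called an \emph{orienting set}. Orienting sets are even, and they form a coset of the boundaries, because reversing the colours on one edge adds the boundary of its quadrilateral. A re-embedding is orientable if and only if there is a colouring in which none of its pairs is monochromatic. We call the orienting set of that colouring the orienting set \emph{of} the re-embedding. All of its corners are broken. We let $\lambda$ denote the least size of an orienting set.

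\begin{lemma}\label{l.orient}
Every orienting set that is minimal under inclusion has nullity at most $k$ in $R$. Furthermore, $2g(G)\leq k+\lambda/2$.
\end{lemma}
\begin{proof}
If an orienting set $W$ has more than one region, then the quadrilaterals of one region give a non-empty boundary contained in $W$. Removing it leaves a smaller orienting set. Thus a minimal $W$ has $\rho(W)=1$, and \eqref{e.gap} gives $n(W)\leq k$.

Now take a colouring with $\lambda$ monochromatic corners. Twisting two of them that are consecutive at their vertex produces two pairs that are not monochromatic. After $\lambda/2$ twists we have an orientable embedding of Euler genus at most $k+\lambda/2$.
\end{proof}

\section{The genus via pseudo-surfaces}\label{s.pseudo}

We now enlarge the class of embeddings over which the genus is minimised. The minimum does not change, but the larger class contains optimal members with much simpler faces.

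\subsection{Pinched rotation systems}

Each edge of $G$ has two \emph{darts}, one leaving each of its ends. Let $\iota$ be the involution that exchanges them. We write $|\pi|$ for the number of cycles of a permutation $\pi$.

\begin{definition}
A \emph{pinched rotation system} is a permutation $\sigma$ of the darts that sends each dart to a dart with the same tail. The cycles of $\sigma$ are its \emph{sheets}, and the cycles of $\sigma\iota$ are its \emph{faces}. Its \emph{cost} is
\[ \Phi(\sigma)=2-2|V(G)|+|E(G)|+|\sigma|-|\sigma\iota|. \]
\end{definition}

Such a system describes a cellular embedding in an oriented pseudo-surface, with a pinch point at each vertex that has more than one sheet. If $G$ is connected and there are no pinch points, then $\Phi(\sigma)$ is twice the genus of the surface.

To \emph{switch} two darts $d,d'$ with the same tail is to replace $\sigma$ by $(d\;d')\sigma$. In each of $\sigma$ and $\sigma\iota$, this splits a cycle if that cycle contains both darts, and otherwise it joins two cycles. When the darts share both a face and a sheet, the switch amounts to drawing a loop across the face and contracting it as in \cite{EMM}.

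\begin{lemma}\label{l.switch}
Let $G$ be a connected graph with at least one edge.
\begin{enumerate}
\item Switching two darts that lie on different sheets, or on the same face, does not increase the cost.
\item The minimum cost is $2g(G)$.
\item Deleting an edge, or deleting a vertex of degree one together with its edge, does not increase the cost.
\end{enumerate}
\end{lemma}
\begin{proof}
A switch changes each of $|\sigma|$ and $|\sigma\iota|$ by one. In the first item either $|\sigma|$ falls or $|\sigma\iota|$ rises. The second item follows, since we can remove all pinch points by switching darts on different sheets.

For the third, consider the oriented ribbon graph whose vertices are the sheets. The difference $|\sigma|-|\sigma\iota|$ is its number of vertices minus its number of boundary components, to which isolated vertices contribute nothing. Deleting an edge changes this difference by one, and lowers it if the edge is a bridge. Both claims follow.
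\end{proof}

\subsection{Keeping the given faces}

Redrawing the inside of a disc within a face is a familiar device (see \cite{MT}). It requires the face to be bounded by a cycle, and this is what pinch points provide.

\begin{proposition}\label{p.kept}
Let $G$ be loopless, $2$-connected and cellularly embedded in a non-orientable surface $\Sigma$. Then there are a cellular embedding of $G$ in the orientable surface $\Sigma'$ of genus $g(G)$, and a set of faces of $G\subset\Sigma$, called the \emph{kept} faces, with the following properties.
\begin{enumerate}
\item Each kept face is bounded by a cycle, and this cycle also bounds a face in $\Sigma'$.
\item If $F'$ is a face in $\Sigma'$, and every cycle formed by edges of its boundary walk is contractible in $\Sigma$, then $\partial F'$ is a sum of boundaries of kept faces.
\end{enumerate}
\end{proposition}
\begin{proof}
Say that $\sigma$ \emph{keeps} a face of $G\subset\Sigma$ if its boundary is a cycle which, in one of its two directions, is a face of $\sigma$. Among the pinched rotation systems of minimum cost, choose $\sigma$ to keep as many faces as possible, and then to have as many faces as possible. No face of $\sigma$ contains two darts with the same tail. Otherwise, switching them would give more faces without raising the cost or disturbing a kept face. Hence each face of $\sigma$ is a cycle, or consists of the two darts of one edge.

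Suppose that a face $C$ of $\sigma$ is a cycle bounding a disc $D$ in $\Sigma$. We claim that every face of $G\subset\Sigma$ in $D$ is kept. These faces are bounded by cycles, since $R$ has no contractible cycle of length two. Delete the vertices and edges in the interior of $D$. We can do this by the operations of Lemma~\ref{l.switch}(3), by first deleting the interior edges outside a forest that joins the interior vertices to $C$. The cost does not rise, and each face that uses no deleted edge survives. Now redraw the deleted part inside the face $C$, just as it lies in $D$. By Euler's formula for the disc, this leaves the cost unchanged. The new system keeps every face in $D$, and every face outside $D$ that was kept before. The claim follows from the choice of $\sigma$.

It remains to remove the pinch points. For each kept face, mark one face of $\sigma$ that traces it. If a dart $d$ lies on a marked face, then the edges of $d$ and $\sigma^{-1}(d)$ are the two edges at a corner of the corresponding kept face. Different darts give different corners. A sheet of $j$ darts that all lie on marked faces thus gives $j$ corners among $j$ edges at a vertex, and so contains all of the darts there. Consequently, at a pinch point every sheet has a dart on an unmarked face. We repeatedly switch two such darts on different sheets, until we have an embedding in a surface $\Sigma'$. The marked faces are unaffected, which gives the first property.

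Since the cost is minimum, each of these switches joins two faces. So the darts of any face $F'$ in $\Sigma'$ are partitioned into faces of $\sigma$. Under the hypothesis of the second property, each of these is a doubled edge or a contractible cycle. The former contribute nothing to $\partial F'$, and by the claim the latter are sums of boundaries of kept faces.
\end{proof}

\section{Replacing planar pieces}\label{s.reduce}

A long thin tube of the surface may carry many short non-contractible curves, and the graph on it may be re-embedded in many ways at no cost. In this section we replace such pieces by pieces of bounded size.

\subsection{Patches}

An \emph{$s$-patch} is a planar graph $P$ with $s$ distinct \emph{roots}, numbered $1,\ldots,s$. Given a graph $H$ and any map $\alpha:\{1,\ldots,s\}\to V(H)$, we form $H\oplus P$ from the disjoint union of $H$ and $P$ by identifying each root $i$ with $\alpha(i)$. Using one handle for each root, we see that
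\begin{equation}\label{e.patch}
g(H\oplus P)\leq g(H)+s.
\end{equation}
Two $s$-patches $P$ and $P'$ are \emph{equivalent} if $g(H\oplus P)=g(H\oplus P')$ for all $H$ and $\alpha$.

To show that there are finitely many equivalence classes, we need to control the faces on which two vertices alternate. Such faces also govern the genus of $2$-amalgamations \cite{DGH}.

\begin{lemma}\label{l.alt}
Suppose that a face of an oriented ribbon graph passes through $6t$ corners that lie alternately at two distinct vertices $u$ and $v$. Then the rotations at $u$ and $v$ can be changed so as to lower the genus by $t$.
\end{lemma}
\begin{proof}
Consider the first six corners. The three at $u$ cut its rotation into three blocks, and we may put these blocks in the other cyclic order. This multiplies the face permutation by a $3$-cycle. If the three corners occur in opposite cyclic orders on the face and at $u$, then the face splits into three, and the genus falls by one. The same holds for $v$.

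If the orders agree at both vertices, then we make the move at $u$. The face remains a single face, with its three segments in the opposite cyclic order. Each segment contains one of the corners at $v$, so the move at $v$ now lowers the genus. In every case the remaining $6t-6$ corners stay in order on one face, and we can repeat the argument.
\end{proof}

\begin{proposition}\label{p.finite}
For each $s$ there are finitely many equivalence classes of $s$-patches.
\end{proposition}
\begin{proof}
A \emph{piece} of a patch is an edge whose ends are roots, or a component of the graph obtained by deleting the roots, together with its edges to the roots. Up to equivalence, a piece attached to at most one root can be deleted. If two or more pieces are attached to exactly the same two roots, then their union has a plane drawing with these roots on a common face, and so can be replaced by one edge. By planarity, at most two pieces are attached to any given set of three or more roots. Hence we may assume that there are at most $2^{s+1}$ pieces. We can exchange these for equivalent ones in turn, regarding the others as part of $H$. So it is enough to consider patches with one piece, attached to at least two roots.

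A \emph{template} is a compact connected orientable surface with boundary, together with disjoint boundary arcs labelled by subsets of $\{1,\ldots,s\}$. Say that $P$ \emph{fits} a template if, after its edges are detached from the roots, it can be drawn there so that each end detached from a root $i$ lies on an arc whose label contains $i$.

Take an embedding of $H\oplus P$ of minimum genus $g$, and let $N$ be a thin regular neighbourhood of $H$. The piece lies in one component $\Omega$ of the complement of $N$. Suppose that it meets $b$ boundary circles of $\Omega$, which belong to $s'\leq s$ components of $N$. Gluing $\Omega$ to $N$ along these circles, and using the superadditivity of genus over disjoint subsurfaces, gives
\[ g\geq g(H)+g(\Omega)+b-s', \]
where $g(\Omega)$ is the genus of $\Omega$. As $b\geq s'$, it follows from \eqref{e.patch} that $g(\Omega)\leq s$ and $b\leq 2s$.

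Read once around one of the $b$ circles, and group the ends of the piece into maximal runs that are attached to the same vertex of $H$. There are fewer than $2s^2(3s+3)$ runs. For otherwise some ordered pair of distinct vertices would occur on $3s+3$ disjoint pairs of consecutive runs, and Lemma~\ref{l.alt} would give $g(H)\leq g-s-1$. Cover each run by an arc, labelled $\alpha^{-1}(u)$ if the run is attached to $u$, and cap off the other boundary circles of $\Omega$. We obtain a template that $P$ fits. Up to homeomorphism, it belongs to a finite list that depends only on $s$.

Suppose that $P'$ also fits this template. By an isotopy we can make its drawing avoid the caps, and move the ends on each arc into one corner at the corresponding vertex of $H$. This embeds $H\oplus P'$ with genus $g$. Hence one-piece patches that fit the same templates from the list are equivalent.
\end{proof}

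\subsection{Reduced graphs}

We can now describe the graphs to which the problem will be reduced. The constant $c_0=c_0(k)$ is chosen in the proof of Proposition~\ref{p.reduce}.

\begin{definition}
A graph $G$, cellularly embedded in a non-orientable surface of Euler genus at most $k$, is \emph{reduced} if the following hold.
\begin{enumerate}
\item[(R1)] $G$ is loopless and $2$-connected.
\item[(R2)] Every contractible cycle of length four in $R$ bounds a single quadrilateral.
\item[(R3)] Some set $Y$ of at most $c_0$ corners meets every non-contractible cycle of length at most $36$ in $R$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{p.reduce}
If the genus of reduced graphs can be computed in polynomial time, then so can the genus of all graphs of Euler genus at most $k$.
\end{proposition}
\begin{proof}
Up to homeomorphism, there are finitely many ways to place at most $36$ numbered points on the boundary of a disc or an annulus. For each placement and each equivalence class, fix a patch in the class that can be drawn with its roots at those points, if there is one. Let $T$ be the greatest number of edges in these representatives. For each two classes of $s$-patches with $s\leq36$, fix also a pair $(H,\alpha)$ that distinguishes them. The genus of each test graph $H\oplus P$ is bounded, by \eqref{e.patch}, and so we can find the class of a given patch in polynomial time using \cite{Mo99}.

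Embed the given graph in a surface of Euler genus at most $k$. Delete its loops and treat its blocks separately. Capping off a regular neighbourhood of a block $G$ gives a cellular embedding of Euler genus at most $k$. If this is orientable, then $g(G)\leq k/2$, and we compute $g(G)$ by \cite{Mo99}. So assume that it is not.

If (R2) fails, then some disc contains at least two edges and is attached to the rest of $G$ at only two vertices. By $2$-connectivity it contains a path between them. Replacing its contents by one edge does not change the genus.

Next find a maximal family of edge-disjoint non-contractible cycles of length at most $36$ in $R$. If it has at most $c_0/36$ members, then its union gives (R3). Otherwise the sunflower lemma gives a subfamily, as large as we please when $c_0$ is large, in which any two members have the same set $S$ of common nodes. If $|S|\geq2$, then each member contains a path that meets $S$ exactly in its two ends, and many of these paths have the same ends. In all cases Lemma~\ref{l.top}(2) applies. It gives an open annulus or disc that is bounded by two walks of length at most $36$ in $R$, and contains more than $T$ quadrilaterals. Cutting this region out yields a patch with more than $T$ edges, whose roots are the at most $36$ occurrences of vertices on its boundary. We replace the patch by its representative. This preserves the genus, and the new graph is drawn in the same surface.

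After either kind of replacement we start again with the new graph. Each replacement lowers the number of edges, and so the process takes polynomial time.
\end{proof}

\section{The structure of a minimum genus embedding}\label{s.structure}

Throughout this section $G\subset\Sigma$ is reduced, and $G\subset\Sigma'$ is given by Proposition~\ref{p.kept}. Our aim is to show that this embedding breaks only $\lambda+O(1)$ corners.

We call the faces of $G\subset\Sigma$ that are not kept \emph{lost}, and we call their corners lost too. Let $\mathcal L$ be the set of lost faces. We identify the sides of each edge in $\Sigma$ and $\Sigma'$ so that the kept faces correspond and, subject to this, so that as few corners as possible are broken. Every broken corner is then lost. In particular, some orienting set consists of lost corners, and we let $W$ be a smallest such set. It is non-empty, as $\Sigma$ is non-orientable. By adding a corner of $W$ to $Y$, we arrange that some lost face has a corner in $Y$. Note that every closed walk of length at most $36$ in $R$ that avoids $Y$ is contractible, since all of the cycles formed by its edges are.

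\subsection{Regular faces}

By Lemma~\ref{l.orient}, the even set $W$ has nullity at most $k$. So all but boundedly many of its corners lie on boundedly many disjoint paths $P_1,\ldots,P_b\subseteq W$. An \emph{ear} is a walk of length at most $12$ along lost corners, whose ends are faces on these paths. It is \emph{local} if its ends lie on the same $P_i$, at distance at most $24$ along it.

\begin{lemma}\label{l.ears}
Only boundedly many faces are ends of ears that are not local.
\end{lemma}
\begin{proof}
Give each $P_i$ a first node $o_i$, and direct each ear with both ends on one path so that it runs forwards. Direct the other ears arbitrarily. To an ear $E$ from $p\in P_i$ to $q\in P_j$ assign the type
\[ \bigl(i,\;j,\;h(P_i[o_i,p]+E+P_j[o_j,q])\bigr). \]
There are boundedly many types. If a second ear $E'$, from $p'$ to $q'$, has the same type, then $E+E'+P_i[p,p']+P_j[q,q']$ is a boundary. Adding it to $W$ gives an orienting set of lost corners. By the choice of $W$,
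\[ |P_i[p,p']+P_j[q,q']|\leq 24. \]
If $i\neq j$, then $p'$ is within distance $24$ of $p$, and $q'$ is within distance $24$ of $q$. If $i=j$, then the sum above equals $P_i[p,q]+P_i[p',q']$. For non-local ears these subpaths are longer than $24$, so they overlap, and the same conclusion holds. Thus the non-local ears of each type have boundedly many ends.
\end{proof}

Call a face on $P_i$ \emph{regular} if it is not an end of a non-local ear, has no corner in $Y$, and is at distance more than $24$ along $P_i$ from every corner of $Y$ on that path. Let $\mathcal F\subseteq\mathcal L$ be the set of regular faces. By Lemma~\ref{l.ears},
\begin{equation}\label{e.regular}
|\mathcal F|\geq |W|/2-O(1).
\end{equation}
An ear that avoids $Y$ and has regular ends is homotopic, with its ends fixed, to the subpath of some $P_i$ between them. Indeed, the two together form a closed walk of length at most $36$ that avoids $Y$.

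\begin{lemma}\label{l.discs}
Let $\mathcal A$ consist of $\mathcal F$ and at most two further lost faces with no corner in $Y$. Let $K$ be the subgraph of $R$ formed by the lost corners outside $Y$ that lie at vertices of faces in $\mathcal A$. Then every cycle of $K$ is contractible.
\end{lemma}
\begin{proof}
At each vertex of $G$ on the cycle, insert a detour to a face of $\mathcal A$ and back. The result is a closed walk in $K$ made of \emph{steps} of length four between faces of $\mathcal A$. A closed subwalk of one or two steps is contractible, and we remove such subwalks for as long as possible. If any steps remain, then among any three consecutive visits to $\mathcal A$ there is a visit to $\mathcal F$. The walk is therefore a concatenation of ears that avoid $Y$ and have regular ends. It is thus homotopic to a closed walk in one of the paths $P_i$, and so is contractible.
\end{proof}

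\subsection{Counting the lost faces}

The next step is to show that the faces in any such set $\mathcal A$ are independent in a space of dimension about $2g(G)$. This is where the second property in Proposition~\ref{p.kept} is used.

\begin{lemma}\label{l.lost}
We have $|W|\leq\lambda+O(1)$ and $|\mathcal L\setminus\mathcal F|=O(1)$.
\end{lemma}
\begin{proof}
Regard $y\in\F^{\mathcal L}$ as a function on the faces in $\Sigma$ that vanishes on the kept faces, and put $\partial y=\sum_F y(F)\,\partial F$. Consider those $y$ for which $\partial y=\partial x$ for some $\F$-valued function $x$ on the faces in $\Sigma'$. They form a subspace of codimension at most $\dim H_1(\Sigma';\F)=2g(G)$, and $y$ determines $x$ up to adding a constant.

Given such $x$ and $y$, and an edge $e$, choose a side of $e$. Let $F$ and $F'$ be the faces on that side in $\Sigma$ and $\Sigma'$, and set
\[ \theta(e)=y(F)+x(F'). \]
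Since $\partial y=\partial x$, this does not depend on the side chosen. Let $J(y)$ be the set of corners whose two edges have different values of $\theta$. It depends linearly on $y$. We make two observations. First, $J(y)$ consists of lost corners, since at a corner of a kept face both edges can be evaluated on the same $F$ and $F'$. Second, $J(y)$ has no corner at a vertex $v$ if $y$ vanishes on all of the faces at $v$. For then no edge at $v$ is in $\partial x$, and so $x$ is constant around $v$ in the surface $\Sigma'$.

Let $U$ be the subspace of those $y$ for which, in addition, $J(y)\cap Y=\emptyset$. By Lemma~\ref{l.orient},
\begin{equation}\label{e.dim}
\dim(\F^{\mathcal L}/U)\leq 2g(G)+|Y|\leq\lambda/2+O(1).
\end{equation}
We claim that every set $\mathcal A$ as in Lemma~\ref{l.discs} is linearly independent in $\F^{\mathcal L}/U$.

Suppose that $y\in U$ is supported on $\mathcal A$. By our observations $J(y)\subseteq K$. By Lemmas~\ref{l.discs} and~\ref{l.top}(1), $K$ lies in a union $\Delta$ of disjoint closed discs. Regard $\theta$ as a function on the quadrilaterals. It changes only across $J(y)$, so it is constant on the connected set $\Sigma\setminus\Delta$. Adding a constant to $x$, we may assume that it vanishes there. Every edge with $\theta(e)=1$ then lies in $\Delta$.

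Let $F'$ be a face in $\Sigma'$ with $x(F')=1$. Each edge $e$ on its boundary either has $\theta(e)=1$ or lies on a face of $\mathcal A$. In the latter case $e$ is homotopic, with its ends fixed, to a path of $K$ through that face. So every cycle formed by these edges is homotopic to a closed curve in $\Delta$, and is contractible. By Proposition~\ref{p.kept}, $\partial F'$ is a sum of boundaries of kept faces. Hence so is $\partial x=\partial y$.

The only non-trivial relation among the face boundaries in $\Sigma$ is that all of them sum to zero. It follows that $y$ is constant on $\mathcal L$. But some lost face has a corner in $Y$, and so is not in $\mathcal A$. Thus $y=0$, proving the claim.

Taking $\mathcal A=\mathcal F$, and comparing \eqref{e.regular} with \eqref{e.dim}, gives $|W|\leq\lambda+O(1)$. As $|W|\geq\lambda$, it also shows that the quotient of $\F^{\mathcal L}/U$ by the span of $\mathcal F$ has bounded dimension. By the claim, the faces of $\mathcal L\setminus\mathcal F$ with no corner in $Y$ have distinct images in this quotient. So there are boundedly many of them, and at most $|Y|$ other faces lie in $\mathcal L\setminus\mathcal F$.
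\end{proof}

Passing from faces to corners now gives the structure that we need.

\begin{theorem}\label{t.structure}
There is a constant $c=c(k)$ such that every reduced graph $G\subset\Sigma$ has an orientable re-embedding of genus $g(G)$ that breaks at most $\lambda+c$ corners.
\end{theorem}
\begin{proof}
We first note that two distinct faces are joined by at most two paths of length two in $R$ that avoid $Y$. Three such paths would pass through different vertices and form three contractible cycles. By Lemma~\ref{l.top}(1), one of these would bound a disc containing the third path, contrary to (R2).

Call a lost face \emph{special} if it is not regular, or if it shares a vertex with a lost face that is not regular. Any two regular faces that share vertices with the same lost face are joined by an ear, which must be local. So by Lemma~\ref{l.lost} there are boundedly many special faces. Broken corners occur only at vertices with at least two lost corners, and we consider these in two groups.

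Suppose first that all of the lost faces at such a vertex are special. Either the vertex has a corner in $Y$, or it joins two distinct special faces by corners outside $Y$. Hence there are boundedly many of these vertices. Each has boundedly many lost corners, since at most one corner outside $Y$ joins it to any one face.

Now suppose that the vertex $v$ lies on a lost face that is not special. Then all of the lost faces at $v$ are regular. Any two lost corners at $v$ form an ear of length two, which is homotopic to a subpath of some $P_i$. This subpath has length at most two by the choice of $W$, and it is not trivial as $R$ has no contractible cycle of length two. So $v$ has exactly two lost corners, and they belong to consecutive faces of $P_i$.

Each pair of consecutive faces arises in this way from at most two vertices. If it arises from both $u$ and $v$, then by (R2) their four lost corners bound the quadrilateral of an edge $uv$. Both sides of this edge are lost, so we were free to identify its sides in either way. Changing the identification interchanges the twisted and unbroken states at each of $u$ and $v$, and affects nothing else. By our choice, at most one of $u$ and $v$ has broken corners. Thus each pair of consecutive faces accounts for at most two broken corners.

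In total at most $|W|+O(1)$ corners are broken, and the result follows from Lemma~\ref{l.lost}.
\end{proof}

\section{Computing the genus}\label{s.alg}

There may be exponentially many re-embeddings as in Theorem~\ref{t.structure}. We now show that their broken corners lie almost entirely on a few shortest paths, and that these paths can be moved to standard positions.

\subsection{Strands}

Let $G\subset\Sigma$ be reduced. Consider an orientable re-embedding $\mu'$, with set of broken corners $X$ and orienting set $W\subseteq X$, such that $|X|\leq\lambda+c$. A \emph{strand} is a shortest path of $R$ that has length at least two, is contained in $W$, and has all of its nodes of degree two in $X$.

\begin{lemma}\label{l.strands}
Only boundedly many corners of $X$ meet nodes whose degree in $X$ is not two. Moreover, all but boundedly many corners of $X$ lie on boundedly many disjoint strands.
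\end{lemma}
\begin{proof}
The set $W$ contains a minimal orienting set. This has nullity at most $k$, and it contains all but at most $c$ corners of $X$. The first statement follows. It also follows that all but boundedly many corners of $X$ lie on boundedly many disjoint paths in $W$ whose nodes have degree two in $X$.

Walk along each of these paths, and start a new section whenever the current one ceases to be a shortest path. Let $Q_1,\ldots,Q_t$ be the completed sections, and let $Q_i'$ be a shorter path with the same ends as $Q_i$. Among any $k+1$ of the even sets $Q_i+Q_i'$, some non-empty collection sums to a boundary. If $t\geq(k+1)(c+1)$, then we could add $c+1$ such boundaries, from disjoint collections, to $W$. This would give an orienting set of size at most $|W|-c-1<\lambda$. So $t$ is bounded. Removing the last corner of each $Q_i$, and discarding paths of length less than two, leaves the required strands.
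\end{proof}

Call a path $P'$ in $R$ an \emph{alternative} to a strand $P$ if it has the same ends and the same length as $P$, and $h(P')=h(P)$.

\begin{lemma}\label{l.move}
Suppose that an alternative $P'$ to a strand $P$ contains no node of $X$ outside $P$. Then there is an orientable re-embedding of the same genus as $\mu'$, with set of broken corners $X+P+P'$ and orienting set $W+P+P'$.
\end{lemma}
\begin{proof}
Put $X'=X+P+P'$. Every node of $P'$ has degree two in $X'$. Define $\mu''$ to agree with $\mu'$ at the vertices not on $P\cup P'$, to agree with $\mu$ at the vertices on $P$ but not on $P'$, and to twist the two corners of $X'$ at each vertex on $P'$. This is a re-embedding.

Since $P+P'$ is a boundary, we can reverse the colours on a set of edges so that the monochromatic corners become $W+P+P'$. At a vertex not on $P\cup P'$, either all of the colours change or none do. At a vertex on $P$ but not on $P'$, no corner is now monochromatic. At a vertex on $P'$, the monochromatic corners are exactly the two that are twisted. Hence no pair of $\mu''$ is monochromatic, and $\mu''$ is orientable.

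To count faces, regard $X$ as a ribbon subgraph of $R$. The faces of $\mu$ that are not nodes of $X$ are faces of $\mu'$. The other faces of $\mu'$ are traced by following the boundary of the ribbon graph $X$, except that on reaching a vertex of $G$ we continue from the flag paired with the current one by $\mu'$. The same description applies to $X'$ and $\mu''$.

Now $P$ and $P'$ have the same length, and together they form an orientation-preserving closed walk, because their sum is a boundary. So there is an isomorphism of ribbon graphs from $X$ to $X'$ that takes $P$ to $P'$ and is the identity near all other nodes. At the vertices of $P$ and of $P'$ the two re-embeddings are twists, so the isomorphism carries one tracing rule to the other. Thus $\mu'$ and $\mu''$ have the same number of faces, and hence the same genus.
\end{proof}

The hypothesis of Lemma~\ref{l.move} can be secured by avoiding only a few nodes.

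\begin{lemma}\label{l.avoid}
If $P$ and $Q$ are disjoint strands, then at most $2^k(c+1)$ nodes of $Q$ lie on alternatives to $P$.
\end{lemma}
\begin{proof}
Let $P$ have ends $p$ and $q$, and let $o$ be an end of $Q$. For each such node $a$, choose an alternative $P_a$ through it, and label $a$ by $h(P_a[p,a]+Q[o,a])$. Suppose that $a$ and $b$ have the same label, where $a$ is no further from $p$ in $R$ than $b$ is. Then
\[ P+Q[a,b]+P_a[p,a]+P_b[b,q] \]
is a boundary. As $P_a$ and $P_b$ are shortest paths, the last two terms have total length at most $|P|$. Adding this boundary to $W$ therefore gives an orienting set of size at most $|W|-|Q[a,b]|$. Hence $|Q[a,b]|\leq c$, and each label occurs at most $c+1$ times.
\end{proof}

\subsection{The algorithm}

Combining these lemmas with Theorem~\ref{t.structure} and Proposition~\ref{p.reduce} gives our main result.

\begin{theorem}\label{t.main}
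For every $k$ there is a polynomial-time algorithm that computes the orientable genus of any graph of Euler genus at most $k$.
\end{theorem}
\begin{proof}
By Proposition~\ref{p.reduce} we may assume that $G\subset\Sigma$ is reduced. Let $c_1$ be a sufficiently large constant depending on $k$. For all nodes $p$ and $q$, all $\eta\in\F^k$, and all sets $A$ of at most $c_1$ nodes, consider the shortest paths $P$ from $p$ to $q$ in $R$ that avoid $A$ and have $h(P)=\eta$. If there are any, then choose one and call it \emph{standard}. It can be found by breadth-first search on pairs consisting of a node and a value of $h$. There are polynomially many standard paths.

The algorithm lists all sets $X$ that are unions of at most $c_1$ standard paths and at most $c_1$ single corners, and in which at most $c_1$ corners meet nodes of degree other than two. For each $X$ it lists the re-embeddings whose set of broken corners is $X$. There are boundedly many of these, since the twist is forced at each vertex of degree two in $X$. It outputs the least genus of an orientable re-embedding on the list. This takes polynomial time, and the output is at least $g(G)$.

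To see that $g(G)$ is attained, start with the re-embedding of Theorem~\ref{t.structure} and the strands of Lemma~\ref{l.strands}. Treat these strands one at a time. For the current strand $P$, let $A$ be the set of nodes of $X$ outside $P$ that lie on alternatives to $P$. Only boundedly many nodes of $X$ lie on none of the strands, and so Lemma~\ref{l.avoid} gives $|A|\leq c_1$. Since $P$ itself avoids $A$, there is a standard alternative $P'$ that avoids $A$. We replace $P$ by $P'$, using Lemma~\ref{l.move}. This preserves the genus, the sizes of $X$ and $W$, and the other strands, so the three lemmas continue to apply with the same bounds. When all of the strands have been treated, we have a re-embedding of genus $g(G)$ that is on the list.
\end{proof}

The algorithm relies on the finite table of patches in Proposition~\ref{p.reduce}, which we have shown to exist but have not listed. Some dependence of the running time on $k$ is unavoidable unless $\mathrm{P}=\mathrm{NP}$, by \cite{Th}. In our algorithm, however, it is the degree of the polynomial that grows with $k$. We do not know whether time $f(k)\,|E(G)|^{d}$ is possible with an absolute constant $d$.

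\end{document}
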